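# On directed curves in the range of planar Brownian motion

Claude

*Autonomous unpublished manuscript*

**Abstract:** Call a planar curve directed if its projection onto some line is monotone. We show that, almost surely, the range of planar Brownian motion contains no directed curve. In particular it contains no $C^1$ arc and no graph of a continuous function. This was known for line segments, by work of Pemantle, and for a mean field model of the range studied by Chayes, Pemantle and Peres in 1997. We also show that the longest monotone graph of bounded mean slope in the Wiener sausage of radius $\varepsilon$ has length $\exp(-\Theta(\sqrt{\log(1/\varepsilon)}))$. This order is attained near the points of infinite multiplicity.

**MSC classification (2020):** 60J65.

## 1. Introduction and statement of main results

Throughout, $(B_t\colon t\ge0)$ is a Brownian motion in the plane started at the origin. Its range contains many arcs. Burdzy (1995) found one of Hausdorff dimension two, and Zhan (2011) an SLE$_2$ curve, which has dimension $5/4$. Much less is known about the curves that the range cannot contain. Pemantle (1997) proved that it contains no line segment, by estimating the probability that the Wiener sausage covers a given segment and summing over a net of segments.

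Call a continuous, non-constant map $\gamma\colon[0,1]\to\mathbb R^2$ a *directed curve* if $t\mapsto\langle\gamma(t),v\rangle$ is nondecreasing for some unit vector $v$. The natural next question is the following.

> Does the range of planar Brownian motion contain a directed curve?

Chayes, Pemantle and Peres (1997), finding the Brownian problem intractable, treat a mean field version. Extending work of Chayes (1995), they show that fractal percolation has no directed crossing whenever its area vanishes. There has been further progress on fractal percolation, see Buczolich et al. (2021), but to our knowledge the Brownian question has remained open even for $C^1$ arcs. There are too many directed curves for a union bound, and near frequently visited points the range has no holes of size comparable to their distance from the point. We answer the question, for all directions at once.

**Theorem 1.1.** *Almost surely, $\{B_t\colon t\ge0\}$ contains no directed curve.*

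Hence the range contains no $C^1$ arc, no convex arc, and no rotated graph of a continuous function on an interval.

Theorem 1.1 follows from a quantitative statement, which is sharp. A *frame* is an orthonormal basis $(u,v)$ of either orientation. A *staircase over* $[s_0,s_1]$, where $s_0<s_1$, is a set
$$\{su+f(s)v\colon s_0\le s\le s_1\}$$
with $f$ nondecreasing, but not necessarily continuous. Its *length* is $s_1-s_0$ and its *rise* is $f(s_1)-f(s_0)$. Let $\tau$ be the exit time from the unit disc. For $\kappa>0$ consider all staircases, in all frames, which lie in the closed $\varepsilon$-neighbourhood of $B[0,\tau]$ and whose rise is at most $\kappa$ times their length. Let $\ell_\kappa(\varepsilon)$ be the supremum of their lengths.

**Theorem 1.2.** *For every $\kappa>0$ there is $C<\infty$ such that, almost surely, for all small $\varepsilon$,*
$$\ell_\kappa(\varepsilon)\ge\exp\big(-C\sqrt{\log(1/\varepsilon)}\big).$$

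We prove this in Section 2 with the idea by which Cammarota and Mörters (2012) measured the largest level sets of planar Brownian motion. Seen from a point sampled from the intersection local time of Bass, Burdzy and Khoshnevisan (1994), the path contains a Poisson process of excursions. One works in this picture, and returns to Brownian motion by the Palm formula.

**Theorem 1.3.** *For every $\kappa>0$ there is $c>0$ such that, almost surely, for all small $\varepsilon$,*
$$\ell_\kappa(\varepsilon)\le\exp\big(-c\sqrt{\log(1/\varepsilon)}\big).$$

Theorems 1.3 and 1.1 are proved in Section 3. As in the upper bound of Cammarota and Mörters, a first moment estimate limits the number of visits to all small sets simultaneously.

Both bounds rest on Proposition 2.3, which contains the new argument. The lowest staircase in a set can be traced without looking ahead. Its points can therefore be predicted from outside, with relative errors which are square summable over the scales. We show that errors of this size hardly affect the Palm density of the occupation measure, so that a point of the lowest staircase behaves much like a fixed point.

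The use of a lowest crossing goes back to Harris (1960). Square sums of this kind appear in Jones (1990), and were applied to the Brownian frontier by Bishop et al. (1997). Palm densities along shrinking domains are used as martingales by Aïdékon, Hu and Shi (2020), and our conditioning on the endpoints of crossings follows Dembo et al. (2001).

## 2. Proof of the lower bound

Write $\mathcal B(x,r)$ for the open disc with centre $x$ and radius $r$. The positive constants $c,C$ may change from line to line, and are absolute unless stated otherwise. By Helly's selection theorem, the compact sets containing a staircase of given length form a closed family in the Hausdorff metric, also if we fix the frame and the interval or bound the rise. The events below are therefore measurable.

Fix a frame, with coordinates $z=(z_1,z_2)$, and define a norm by
$$\|z\|^2=(z_1+z_2)^2+10^{-6}(z_1-z_2)^2,\qquad\text{so that}\quad \|z\|/\sqrt2\le|z|\le1000\,\|z\|.$$
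By an *ellipse* we mean a set $E(x,r)=\{z\colon\|z-x\|<r\}$. The *crossings* of $E(x,r)$ by a path are its successive pieces from a visit to $\overline E(x,r/2)$ until the next exit from $E(x,r)$. A *bridge* of $E(x,r)$ is a Brownian motion started at some $y\in\partial E(x,r/2)$, stopped on leaving $E(x,r)$, and conditioned to leave at some $b\in\partial E(x,r)$. We first collect some standard facts.

**Lemma 2.1.**

*(a) Take finitely many ellipses with disjoint closures inside a bounded domain. Consider a Brownian motion killed on leaving the domain, or its transform by a positive harmonic function, started outside the ellipses. Given the pieces of the path outside the crossings, the crossings are independent bridges with the prescribed endpoints.*

*(b) Suppose an event is determined at a stopping time at which the path lies in $\overline E(x,r/4)$. Then its probabilities for a bridge of $E(x,r)$, and for Brownian motion with the same starting point killed on leaving $E(x,r)$, differ by a factor between $c$ and $C$. Moreover, a bridge avoids $\overline E(x,r/4)$ with probability at least $c$.*

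*(c) The expected occupation measure of a bridge of $E(x,r)$ has a density $g$ which satisfies $c\le g\le C$ and $r|\nabla g|+r^2|\nabla^2g|\le C$ on $\overline E(x,r/4)$.*

*Proof.* Part (a) follows from the strong Markov property at the beginnings and ends of the crossings, since a harmonic transform only changes the law of the exit point.

For the rest, scale to $E(0,1)$ and let $\mathsf G$ and $\mathsf P$ be its Green function and Poisson kernel. A bridge is the transform of Brownian motion by $\mathsf P(\cdot,b)$, so the first claim of (b) is Harnack's inequality. The probability in the second claim is the Poisson kernel of $E(0,1)\setminus\overline E(0,1/4)$ at $(y,b)$, divided by $\mathsf P(y,b)$. This is a positive continuous function on a compact set. Finally,
$$g(z)=\mathsf G(y,z)\,\frac{\mathsf P(z,b)}{\mathsf P(y,b)}.$$
Both factors are harmonic and lie between $c$ and $C$ on $E(0,1/3)$, which gives (c). ∎

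Next we recall the Palm representation. Fix $0<a<\frac12$. For $x\in\mathcal B(0,1)\setminus\{0\}$ let $h$ be the Green function of the unit disc with pole $x$, normalised so that $h(z)\sim\log(1/|z-x|)$ as $z\to x$. Let $H^x$ be the law of excursions from $x$ which is strong Markov with the transition densities of the $h$-process and satisfies
$$H^x\big(\text{the excursion hits }\partial\mathcal B(x,r)\big)\sim a\log(1/r)\qquad\text{as } r\downarrow0.\tag{2.1}$$
Concatenate an $h$-process from $0$ to $x$, the excursions of a Poisson process with intensity $\mathrm{Leb}_{[0,1]}\otimes H^x$, and a Brownian motion from $x$ to the unit circle, all independent. Denote the law of the resulting path by $\mathbb Q^x_a$. The following is contained in Theorems 1.1 and 5.2 of Bass et al. (1994).

**Lemma 2.2.** *There are a random measure $\beta_a$, almost surely nonzero, and a function $w\ge0$ such that, for all measurable $F\ge0$,*
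$$\mathbb E\int F\big(x,B|_{[0,\tau]}\big)\,\beta_a(dx)=\int_{\mathcal B(0,1)}w(x)\int F(x,\omega)\,\mathbb Q^x_a(d\omega)\,dx .$$

Let $\Delta_t=\{z\colon z_1\ge0,\ z_2\ge0,\ z_1+z_2\le t\}$. For a compact set $S$ and $t\in\mathbb R$ define
$$\sigma(t)=\sup\{s>0\colon S\cap\Delta_t\text{ contains a staircase over }[0,s]\},$$
where staircases are taken in the fixed frame and $\sup\emptyset=0$. Put $t_0=1/20$. Our main estimate says that about $\log(1/\varepsilon)$ bridges are necessary and sufficient to carry a staircase.

**Proposition 2.3.** *Let $0<\varepsilon\le1/64$, and let $S$ be the closed $\varepsilon$-neighbourhood of the union of $N\ge1$ independent bridges of $E(0,1)$ with arbitrary given endpoints. For every $0<\theta<1$ there is $C_\theta$, depending only on $\theta$, such that*
$$\mathbb P\big(\sigma(t_0)\ge\theta t_0\big)\le C_\theta\sqrt{\frac N{\log(1/\varepsilon)}},\tag{2.2}$$
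$$\mathbb P\big(\sigma(t_0)\le\theta t_0\big)\le C_\theta\sqrt{\frac{\log(1/\varepsilon)}N}+C_\theta\,\varepsilon^{c}.\tag{2.3}$$

We postpone its proof and first deduce Theorem 1.2.

Fix $x$ and work under $\mathbb Q^x_a$ in the standard frame. For a large integer $m$ put $\rho=4^{-m}$, and consider the $m$ ellipses $E(y_i,\rho)$ with centres $y_i=x+(3000\,i\rho,0)$, $1\le i\le m$. Their closures are disjoint and lie in $\mathcal B(x,2^{-m})\setminus\{x\}$.

Note that $E(y_i,\rho/2)\supset\mathcal B(y_i,\rho/4)$ and $E(y_i,\rho)\subset\mathcal B(y_i,1000\rho)$. We apply the exit probabilities for annuli, with $m$ large. A Brownian motion hits $E(y_i,\rho/2)$ before the unit circle with probability at least $1/3$ if it starts on $\partial\mathcal B(x,2^{-m})$, and with probability at least $1-10/m$ if it starts on $\partial E(y_i,\rho)$. Started on $\partial\mathcal B(x,2^{-m})$, it therefore completes $m$ crossings of $E(y_i,\rho)$ with probability at least an absolute constant $c_0$. The same holds for the $h$-process, because $h$ is larger on the ellipses than on $\partial\mathcal B(x,2^{-m})$.

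Retain only the parts of the excursions after their first visit to $\partial\mathcal B(x,2^{-m})$. By (2.1), the number of these parts which cross $E(y_i,\rho)$ at least $m$ times is Poisson with mean at least $c_0am/2$. Put $c_1=c_0a/4$. Outside an event of probability at most $me^{-cam}$, each of the $m$ ellipses is crossed at least $c_1m^2$ times.

Let $\theta=1/(1+\kappa)$. If $\sigma(t_0)>\theta t_0$, then there is a staircase of length $s>\theta t_0$ with rise at most $t_0-s<\kappa s$. Choose $\lambda>0$ with $C_\theta\sqrt{\lambda/c_1}\le1/4$, and let $\varepsilon_m=\exp(-\lambda m^2)$. Condition as in Lemma 2.1(a), and apply (2.3) in each rescaled ellipse with $\varepsilon=\varepsilon_m/\rho$. For large $m$ the ellipses provide such a staircase independently, each with probability at least $1/2$. Hence
$$\mathbb Q_a^x\big(\ell_\kappa(\varepsilon_m)<\theta t_04^{-m}\big)\le2^{-m}+me^{-cam}.$$

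Let $\mathcal A$ be the event that $\ell_\kappa(\varepsilon_m)<\theta t_04^{-m}$ for infinitely many $m$. It does not depend on $x$, and $\mathbb Q^x_a(\mathcal A)=0$ by the Borel–Cantelli lemma. Lemma 2.2 gives $\mathbb E[\beta_a(\mathbb R^2)\mathbf 1_{\mathcal A}]=0$, so $\mathbb P(\mathcal A)=0$. As $\ell_\kappa$ is monotone, Theorem 1.2 follows.

The proof of Proposition 2.3 starts with a deterministic lemma. The curve
$$\Gamma(t)=\big(\sigma(t),\,t-\sigma(t)\big),\qquad t\in\mathbb R,$$
should be thought of as the lowest staircase in $S$, with its jumps filled in.

**Lemma 2.4.** *For every compact set $S$ the function $\sigma$ is nondecreasing and $1$-Lipschitz, it vanishes on $(-\infty,0]$, and*
$$\mathrm{Leb}\{t\in[0,t_0]\colon\Gamma(t)\in\operatorname{int}S\}\le\sigma(t_0)\le\mathrm{Leb}\{t\in[0,t_0]\colon\Gamma(t)\in S\}.$$

*Proof.* If a staircase over $[0,s]$ lies in $\Delta_{t+\eta}$ and $s>\eta$, then its part over $[0,s-\eta]$ lies in $\Delta_t$. This gives the Lipschitz property, and the other two properties of $\sigma$ are clear. Since $\sigma(t_0)=\int_0^{t_0}\sigma'(t)\,dt$, it remains to consider a point $t>0$ at which $\sigma$ is differentiable.

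Suppose that $\sigma'(t)>0$. For $t'<t$ pick $s\in(\sigma(t'),\sigma(t)]$ and a staircase $f$ over $[0,s]$ in $S\cap\Delta_t$. It does not lie in $\Delta_{t'}$, so $t'<s+f(s)\le t$. As $t'\uparrow t$, the points $(s,f(s))\in S$ converge to $\Gamma(t)$. Hence $\Gamma(t)\in S$.

Suppose that $\Gamma(t)\in\operatorname{int}S$, and let $\eta>0$ be small. If $\sigma(t)>0$, take a staircase over $[0,s]$ in $S\cap\Delta_t$ with $s$ close to $\sigma(t)$, and extend it by the constant $t-s$ on $(s,s+\eta]$. If $\sigma(t)=0$, take the constant $t$ on $[0,\eta]$. In both cases we obtain a staircase in $S\cap\Delta_{t+\eta}$. Thus $\sigma(t+\eta)\ge\sigma(t)+\eta$, and $\sigma'(t)=1$. ∎

We now count crossings of ellipses which shrink towards a moving target. Let $r_j=8^{-j}$ and $x_0=0$, and let $\mathcal F_0$ be trivial. Regard the $N$ given bridges as the crossings of $E_0=E(0,1)$. Given $\mathcal F_j$ and $E_j=E(x_j,r_j)$, let $x_{j+1}$ be any $\mathcal F_j$-measurable point with
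$$\delta_j:=\|x_{j+1}-x_j\|/r_j\le1/16 .$$
Then $\overline E_{j+1}\subset E(x_j,r_j/4)$. Let $\mathcal F_{j+1}$ be generated by $\mathcal F_j$ and by what remains of the crossings of $E_j$ when the crossings of $E_{j+1}$ are cut out. We call such a sequence $(x_j)$ *predictable*.

Let $N_j$ be the number of crossings of $E_j$. By Lemma 2.1(a) and induction, given $\mathcal F_j$ these crossings are independent bridges. Let $M_j$ be the sum of their densities from Lemma 2.1(c). On $E(x_j,r_j/2)$ this is the conditional density of the occupation measure given $\mathcal F_j$. In other words, $M_j(z)$ is the density on $\mathcal F_j$ of the Palm measure of the occupation measure at $z$. Put
$$X_j=1+M_j(x_j),\qquad G_j=r_j\nabla M_j(x_j).$$
By Lemma 2.1(c), $X_j$ is comparable to $1+N_j$ and $|G_j|\le CX_j$. For fixed $\eta>0$ and $p\in\{\frac12,-\frac12\}$, the quantity
$$U_j=X_j^{\,p}+\eta\,|G_j|^2X_j^{\,p-2}$$
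is therefore comparable to $(1+N_j)^p$.

**Lemma 2.5.** *There is an absolute constant $\eta>0$ such that, on $\{N_j\ge1\}$,*
$$\mathbb E[U_{j+1}\mid\mathcal F_j]\le\begin{cases}(1+C\delta_j^2)\,U_j-cN_j^{-1/2}&\text{if }p=\frac12,\\[1mm] (1+C\delta_j^2+C/N_j)\,U_j&\text{if }p=-\frac12.\end{cases}$$

*Proof.* In this proof we condition on $\mathcal F_j$, drop the index $j$, and use primes for the index $j+1$.

Each of the $N$ bridges contributes independently to $M'$. By Lemma 2.1(b), the number of its crossings of $E'$ has a uniformly geometric tail, and is zero with probability at least $c$. Near $x'$ the mean of its contribution is its own density $g$, because both functions are continuous densities of its expected occupation measure. By Lemma 2.1(c) we may differentiate this identity under the expectation.

Hence $\hat X:=\mathbb EX'=1+M(x')$ and $\mathbb EG'=\frac18r\nabla M(x')$. Both $X$ and $\hat X$ are comparable to $N$. Taylor's formula gives
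$$|\hat X-X|\le C\delta|G|+C\delta^2N,\qquad|\mathbb EG'|\le\tfrac18|G|+C\delta N.\tag{2.4}$$
The contributions to $X'$ and $G'$ have bounded fourth moments. Those to $X'$ have variance at least $c$, as they have mean at least $c$ and vanish with probability at least $c$. Therefore
$$\mathbb E(X'-\hat X)^2\ge cN,\qquad\mathbb E(X'-\hat X)^4\le CN^2,\qquad\mathbb E|G'|^2\le\tfrac1{32}|G|^2+C\delta^2N^2+CN.\tag{2.5}$$
In particular, $\mathbb P(X'<\hat X/2)\le CN^{-2}$ and $\mathbb P(X'<X/2)\le C\delta^2+C/N$.

Write $Y=|G|^2X^{p-2}$. On $\{X'\ge X/2\}$ we have $Y'\le2^{5/2}|G'|^2X^{p-2}$. Elsewhere we use $Y'\le C(X')^p$, which is at most $CN^p$ on $\{\hat X/2\le X'<X/2\}$ and at most $C\max(1,N^p)$ on $\{X'<\hat X/2\}$. With (2.5) this yields
$$\mathbb EY'\le\tfrac12Y+C\delta^2N^p+C_2N^{p-1}.\tag{2.6}$$
By (2.4) and the inequality of arithmetic and geometric means, for $0<\eta\le1$,
$$\hat X^p\le X^p+C\delta|G|X^{p-1}+C\delta^2X^p\le X^p+\tfrac\eta2\,Y+C\eta^{-1}\delta^2X^p.\tag{2.7}$$

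Let $p=\frac12$. Hölder's inequality and (2.5) give $\mathbb E|X'-\hat X|\ge c\sqrt N$. By the Cauchy–Schwarz inequality,
$$\sqrt{\hat X}-\mathbb E\sqrt{X'}=\frac{\mathbb E\big(\sqrt{X'}-\sqrt{\hat X}\big)^2}{2\sqrt{\hat X}}\ge\frac{\big(\mathbb E|X'-\hat X|\big)^2}{8\hat X^{3/2}}\ge c_2N^{-1/2}.$$
Together with (2.6) and (2.7) this proves the first claim, with $\eta=\min\{1,c_2/(2C_2)\}$.

Let $p=-\frac12$. Since $X'\ge1$, Taylor's formula gives
$$(X')^{-1/2}\le\hat X^{-1/2}-\tfrac12\hat X^{-3/2}(X'-\hat X)+C\hat X^{-5/2}(X'-\hat X)^2+\mathbf 1\{X'<\hat X/2\}.$$
Hence $\mathbb E(X')^{-1/2}\le\hat X^{-1/2}+CN^{-3/2}$, and the second claim follows from (2.6) and (2.7). ∎

**Lemma 2.6.** *Let $x_0,\dots,x_n$ be predictable, $n\ge1$, and put $\Sigma=\sum_{j<n}\delta_j^2$. For every $A>0$,*
$$\mathbb P(N_n\ge1,\ \Sigma\le A)\le Ce^{CA}\sqrt{N/n},\qquad\mathbb P(N_n\le n,\ \Sigma\le A)\le Ce^{CA}\sqrt{n/N}.$$

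*Proof.* Take $p=\frac12$ and put $\Pi_j=\prod_{i<j}(1+C\delta_i^2)$, with $C$ as in Lemma 2.5. If $N_j=0$, then $N_{j+1}=0$ and $U_{j+1}=U_j=1$. As $\Pi_{j+1}$ is $\mathcal F_j$-measurable, Lemma 2.5 shows that $U_j/\Pi_j$ is a nonnegative supermartingale, and that
$$Z=\sum_{j<n}\mathbf 1\{N_j\ge1\}\,N_j^{-1/2}\,\Pi_{j+1}^{-1}\qquad\text{satisfies}\qquad\mathbb EZ\le CU_0\le C\sqrt N.$$
By the maximal inequality, the supermartingale exceeds $\sqrt n$ with probability at most $C\sqrt{N/n}$. If it does not, and if $N_n\ge1$ and $\Sigma\le A$, then $1\le N_j\le Ce^{CA}n$ for all $j<n$, and so $Z\ge ce^{-CA}\sqrt n$. Markov's inequality gives the first bound.

Now take $p=-\frac12$, and let $T$ be the minimum of $n$ and the first $j$ with $N_j\le n$. By Lemma 2.5, the process $U_j\prod_{i<j}(1+C\delta_i^2+C/n)^{-1}$ stopped at $T$ is a nonnegative supermartingale. Its initial value is at most $CN^{-1/2}$. On $\{N_n\le n,\ \Sigma\le A\}$ its final value is at least $ce^{-CA}n^{-1/2}$, which gives the second bound. ∎

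*Proof of Proposition 2.3.* Let $n\ge1$ be the largest integer with $r_n\ge8\varepsilon$, so that $n$ is comparable to $\log(1/\varepsilon)$. Fix $t\in[0,t_0]$ and predict $\Gamma(t)$ by linear extrapolation,
$$x_{j+1}=2\Gamma(t-2r_j)-\Gamma(t-4r_j),\qquad0\le j<n.$$
These points lie on the line $z_1+z_2=t$. We have $\Gamma(t)-x_{j+1}=(d_j(t),-d_j(t))$, where
$$d_j(t)=\sigma(t)-2\sigma(t-2r_j)+\sigma(t-4r_j).$$
By Lemma 2.4, $|d_j(t)|\le2r_j$. Hence
$$\|\Gamma(t)-x_j\|\le0.032\,r_j\qquad\text{for }1\le j\le n.\tag{2.8}$$
Thus $\delta_j\le0.036$ for $j\ge1$. Moreover $x_1=(0,t)$ is deterministic, and $\delta_0\le1/16$.

We check by induction that $x_{j+1}$ is $\mathcal F_j$-measurable for $1\le j<n$. The crossings of $E_j$ lie in the half plane $z_1+z_2\ge t-r_j$. As $\sqrt2\,\varepsilon<r_j$, their $\varepsilon$-neighbourhoods miss $\Delta_{t-2r_j}$. So $S\cap\Delta_{t-2r_j}$ is $\mathcal F_j$-measurable, and this set determines $x_{j+1}$. The sequence $x_0,\dots,x_n$ is therefore predictable.

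Write $\Sigma(t)$ for the sum in Lemma 2.6, and note that $\Sigma(t)\le C+C\sum_{j\ge0}d_j(t)^2/r_j^2$. Let $\psi=\sigma'\mathbf 1_{[0,t_0]}$, which takes values in $[0,1]$. By Plancherel's theorem,
$$\int_0^{t_0}\sum_{j\ge0}\frac{d_j(t)^2}{r_j^2}\,dt\le\frac1{2\pi}\int_{\mathbb R}|\hat\psi(\xi)|^2\sum_{j\ge0}\frac{|1-e^{-2ir_j\xi}|^4}{(r_j\xi)^2}\,d\xi\le C,$$
because the last sum is bounded uniformly in $\xi$. This bound holds for every realisation. We can therefore fix $A$, depending only on $\theta$, such that always
$$\mathrm{Leb}\{t\in[0,t_0]\colon\Sigma(t)>A\}\le\tfrac12\min(\theta,1-\theta)\,t_0.\tag{2.9}$$

If $\Gamma(t)\in S$, then by (2.8) some bridge enters $E(x_n,r_n/2)$, so $N_n\ge1$. Lemma 2.6 gives, for every $t$,
$$\mathbb P\big(\Gamma(t)\in S,\ \Sigma(t)\le A\big)\le C_\theta\sqrt{N/n}.$$
If $\sigma(t_0)\ge\theta t_0$, then by Lemma 2.4 and (2.9) this event occurs for a set of $t$ of measure at least $\theta t_0/2$. Fubini's theorem and Markov's inequality give (2.2).

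For (2.3), cover $E(x_n,r_n/16)$ by a bounded number of discs of radius $\varepsilon/4$ with centres in this set. This is possible as $r_n<64\varepsilon$, and the discs lie in $E(x_n,r_n/4)$. By Lemma 2.1(b), given $\mathcal F_n$, each crossing of $E_n$ hits a given one of them with probability at least $c$. If all the discs are hit, then $\Gamma(t)\in\operatorname{int}S$ by (2.8). Hence, by Lemma 2.6,
$$\mathbb P\big(\Gamma(t)\notin\operatorname{int}S,\ \Sigma(t)\le A\big)\le C_\theta\sqrt{n/N}+Ce^{-cn}.$$
If $\sigma(t_0)\le\theta t_0$, then by Lemma 2.4 and (2.9) this event occurs for a set of $t$ of measure at least $(1-\theta)t_0/2$. We conclude as before. ∎

## 3. Proof of the upper bound

Run the Brownian motion until its exit time $\tau'$ from $\mathcal B(0,4)$, and again write $\rho=4^{-m}$. In this section constants may depend on $\kappa$.

**Lemma 3.1.** *There is a constant $C_3$ such that, almost surely, for all large $m$ and all frames, every ellipse $E(z,\rho)\subset\mathcal B(0,3)$ is crossed at most $C_3m^2$ times before $\tau'$.*

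*Proof.* The endpoints of a crossing are more than $\rho/3$ apart. Let $y$ be a point of the grid $\frac\rho{10}\mathbb Z^2$ nearest to its starting point. Then the crossing contains a passage from $\overline{\mathcal B}(y,\rho/10)$ to $\partial\mathcal B(y,\rho/5)$. Only a bounded number of grid points can arise from one ellipse, so it suffices to bound the number of passages at each grid point in $\mathcal B(0,4)$.

After each passage, the path reaches $\partial\mathcal B(y,8)$ before returning to $\overline{\mathcal B}(y,\rho/10)$ with probability $\log2/\log(80/\rho)\ge c/m$. For an integer $K$, the probability of more than $Km^2$ passages before $\tau'$ is therefore at most $e^{-cKm}$. There are at most $C16^m$ grid points, and the Borel–Cantelli lemma applies if $K$ is large. ∎

**Lemma 3.2.** *There is a constant $L$ such that, almost surely, $\ell_\kappa(e^{-Lm^2})\le2^{-m}$ for all large $m$.*

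*Proof.* Let $\varepsilon=e^{-Lm^2}$. Given a frame, call an ellipse $E(z,\rho)$ *$q$-passable* if the $2\varepsilon$-neighbourhood of its crossings, translated by $-z$ and scaled by $1/\rho$, satisfies $\sigma(t_0)\ge1/q$.

Suppose that $m$ is large and $\ell_\kappa(\varepsilon)>2^{-m}$. By subdividing, we find in the $\varepsilon$-neighbourhood of $B[0,\tau]$ a staircase of length exactly $2^{-m}$ and rise at most $2\kappa2^{-m}$. It lies in $\mathcal B(0,2)$. Rotating it about the origin by an angle at most $\varepsilon/2$, we obtain such a staircase $f$ in the $2\varepsilon$-neighbourhood, whose frame belongs to a fixed set of at most $C/\varepsilon$ frames. We work in this frame.

Put $k=\lfloor2^m/10^4\rfloor$. The domain of $f$ contains at least $2k$ blocks $[3000i\rho,(3000i+1)\rho]$ with $i\in\mathbb Z$. On at least $k$ of them the rise is at most $2\kappa2^{-m}/k\le C\rho$. Divide each of these $k$ blocks into $q$ equal parts. If $q\ge80$ is large enough, depending only on $\kappa$, then each has a part $[s,s+\rho/q]$ on which the rise is at most $\rho/80$.

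For such a part let $z=(s,y)$, where $y$ is $f(s)$ rounded down to a multiple of $\rho/80$. The staircase over this part lies in $z+\rho\Delta_{t_0}$. Every point of the path within distance $2\varepsilon$ of this triangle lies in $E(z,\rho/2)$, and hence on a crossing of $E(z,\rho)$. So $E(z,\rho)$ is $q$-passable. We have found $k$ such ellipses in $\mathcal B(0,3)$, and their closures are disjoint.

We count the families which can arise in this way. The centres lie in the lattice $\frac\rho q\mathbb Z\times\frac\rho{80}\mathbb Z$, and there are at most $C16^m$ choices for the first centre. In lattice units, the increments of the two coordinates from one centre to the next are nonnegative integers with total at most $Ck$. Each frame therefore has at most $C16^m2^{Ck}$ families.

Fix a frame and a family. If the closure of one of its ellipses contains the origin, discard that ellipse. Condition as in Lemma 2.1(a), which determines the numbers of crossings. If these are all at most $C_3m^2$, then by (2.2) the ellipses are $q$-passable independently, each with probability at most
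$$C\sqrt{\frac{C_3m^2}{\log(\rho/2\varepsilon)}}\le CL^{-1/2}$$
for large $m$. Hence the probability that $\ell_\kappa(\varepsilon)>2^{-m}$ while the bound of Lemma 3.1 holds at level $m$ is at most
$$Ce^{Lm^2}\,16^m\,2^{Ck}\,\big(CL^{-1/2}\big)^{k-1}.$$
The constants $C$ do not depend on $L$, and $k$ grows exponentially in $m$. For large $L$ the bound is therefore summable, and the claim follows from the Borel–Cantelli lemma and Lemma 3.1. ∎

As $\ell_\kappa$ is monotone, Lemma 3.2 implies Theorem 1.3.

It remains to deduce Theorem 1.1. Applying Theorem 1.3 to all integers $\kappa$, we see that almost surely $B[0,\tau]$ contains no staircase in any frame. By scaling, the same holds for $B[0,\tau_R]$ for all integers $R\ge1$, where $\tau_R$ is the exit time from $\mathcal B(0,R)$.

Suppose that a curve $\gamma$ in the range is directed with respect to $v$. By Baire's theorem, one of the closed sets $B[0,\tau_R]$ contains a nonempty relatively open subset $O$ of $\gamma[0,1]$. If $\gamma$ were constant on a component of $\gamma^{-1}(O)$, that component would be open and closed in $[0,1]$, and $\gamma$ would be constant. After restricting $\gamma$ to a subinterval, we may therefore assume that it lies in $B[0,\tau_R]$.

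If the projection of $\gamma$ orthogonal to $v$ is constant, then $\gamma$ traces a line segment, which is a staircase in a suitable frame. Otherwise there are a unit vector $u\perp v$ and a time $t_1$ with $\langle\gamma(t_1),u\rangle>\langle\gamma(0),u\rangle$. For $s$ between these two values let $t(s)$ be the first time at which $\langle\gamma,u\rangle=s$. Then $t(s)$ is increasing, so $f(s)=\langle\gamma(t(s)),v\rangle$ is nondecreasing, and the points $\gamma(t(s))=su+f(s)v$ form a staircase. Both cases are impossible, which proves Theorem 1.1.

## 4. Outlook

Our results do not decide whether the range contains a rectifiable curve, nor do they determine the least dimension of a curve in the range, a problem going back to Burdzy (1990). The order structure of staircases is essential to our proof. It provides a lowest staircase, whose initial part depends only on the set in a half plane. A shortest curve, in contrast, may use information from far ahead, and then Lemma 2.6 does not apply.

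Two quantitative questions also remain. We do not know whether $\log(1/\ell_\kappa(\varepsilon))/\sqrt{\log(1/\varepsilon)}$ converges. Moreover, the staircases in Theorem 1.2 may jump across holes, which a continuous curve cannot do. We conjecture that directed curves in the $\varepsilon$-neighbourhood of $B[0,\tau]$ have diameter at most $\varepsilon^c$ for some $c>0$ and all small $\varepsilon$.
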